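\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\check{\mathfrak{g}}}
\newcommand{\Jb}{\bar{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Itop}{\mathcal{I}^{\mathrm{top}}}
\newcommand{\Ialg}{\mathcal{I}^{\mathrm{alg}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
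\DeclareMathOperator{\Gr}{Gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Moduli of bundles and the universal centraliser]{The cohomology ring of the moduli space of bundles on a curve and logarithmic forms on the universal centraliser}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every semisimple group and every topological type, we identify the cohomology of the moduli stack of semistable bundles on a curve with one coherent cohomology group of logarithmic forms on the compactified universal centraliser of the Langlands dual group. The Atiyah--Bott generators act by the operations of the Cartan calculus. This gives a precise form to a prediction of Rozansky and Witten, and extends the King--Newstead decomposition from rank two to all groups. As applications, we prove the conjecture of Lim, Moreira and Pi on the Chern filtration in rank three, and show that the symmetry they asked about fails in every higher rank.
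\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a compact simply connected Lie group of rank $\ell$, let $\xi$ lie in its centre, and let $\Sigma$ be a compact Riemann surface of genus $g\geq 1$. The group $K$ acts by conjugation on
\[
R_g(\xi)=\Big\{(A_1,\ldots,A_g,B_1,\ldots,B_g)\in K^{2g} \;\Big\vert\; \prod_{i=1}^g[A_i,B_i]=\xi\Big\}.
\]
Let $G$ be the complexification of $K/Z(K)$. The element $\xi$ determines a topological type $d\in\pi_1(G)$. Let $\cM$ be the stack of $G$-bundles of type $d$ on $\Sigma$, and $\cM^{ss}$ its semistable part. Then $H^*_K(R_g(\xi))=H^*(\cM^{ss})$; all cohomology has complex coefficients. If $K=SU(r)$ and $d$ is prime to $r$, this is the cohomology ring of the smooth projective variety $N_{r,d}$ of stable bundles of rank $r$ with fixed determinant of degree $d$.

Let $A=H^*(BG)=\CC[\ft]^W$, a polynomial ring on homogeneous invariants $u_1,\ldots,u_\ell$. Choose a symplectic basis $\gamma_1,\ldots,\gamma_{2g}$ of $H^1(\Sigma)$, with $\gamma_i\gamma_{i+g}=[\mathrm{pt}]$. For $u\in A$, the corresponding characteristic class of the universal bundle on $\cM\times\Sigma$ has a K\"unneth decomposition
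\[
a_u\otimes 1+\sum_{i=1}^{2g}b_u^i\otimes\gamma_i+f_u\otimes[\mathrm{pt}].
\]

\begin{thm}[\cite{AB}]
The ring $\DD=H^*(\cM)$ is the free graded commutative algebra on the classes $a_{u_k},b^i_{u_k},f_{u_k}$, and the restriction $\DD\to H^*(\cM^{ss})$ is surjective.
\end{thm}

The problem is to understand the quotient. The conjectures of Newstead and Ramanan were the first statements about it, and one of them has the following generalisation.

\begin{thm}[\cite{EK1}]\label{ek}
The image of $A$ in $H^*(N_{r,d})$ is zero in degrees above $2r(r-1)(g-1)$.
\end{thm}

Teleman and Woodward \cite{TW} proved the analogue for Chern classes. Weitsman \cite{Wei} and Gamse and Weitsman \cite{GW} looked for a geometric source of such relations, and on parabolic moduli spaces they found one in sections of line bundles with no common zero. In rank two the whole ring is understood \cite{Bar,KN,ST,Z1}, and it has a structure conjectured by Mumford.

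\begin{thm}[\cite{KN}]\label{kn}
Let $\Lambda^k_0$ be the primitive part of $\Lambda^kH^1(\Sigma)$. Then $H^*(N_{2,1})\cong\bigoplus_{k<g}\Lambda_0^k\otimes R_{g-k}$, where $R_h$ is the ring of $Sp(2h)$-invariants in genus $h$.
\end{thm}

In higher rank there are complete sets of relations for vector bundles \cite{Kir,EK2} and formulas for the intersection pairings \cite{Wit,JK,Mei}. These determine $H^*(N_{r,d})$, but it has been difficult to read off its structure from them.

Our aim is to give a geometric model of the entire ring, for every $G$ and $d$. Let $\check G$ be the adjoint group whose Lie algebra is Langlands dual to that of $G$. The centralisers of regular elements of this Lie algebra form a commutative group scheme $J\to\Spec A$, the \emph{universal centraliser}, which is a symplectic variety of dimension $2\ell$. B\u{a}libanu \cite{Bal} constructed a smooth fibrewise compactification $\Jb\to\Spec A$. Its boundary $D=D_1+\cdots+D_\ell$ has simple normal crossings, and $\Omega=\Omega^1_{\Jb}(\log D)$ is a symplectic vector bundle. Put
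\[
\cF=(\Lambda^\bullet\Omega)^{\otimes g}.
\]
The type $d$ has a unique representative $\beta=\sum\beta_j\alpha_j$ in the coweight lattice with $0<\beta_j\leq1$, where the $\alpha_j$ are the simple coroots. It determines a line bundle $\cL_d$ on $\Jb$, of rational class $-\sum\beta_jD_j$. For $u\in A$, the Hamiltonian vector field $v_u$ is tangent to $D$ and acts on $\cL_d$. Finally, the unit section of $J$ has a class $\one\in H^\ell(\Jb,\cF\otimes\cL_d)$. All of these objects are defined in Section \ref{algebra}. Our theorem is the following.

\begin{thm}\label{main}
We have $H^i(\Jb,\cF\otimes\cL_d)=0$ for $i\neq\ell$, and there is a unique isomorphism
\[
H^*(\cM^{ss})\;\cong\;H^\ell\big(\Jb,\ \Omega^\bullet_{\Jb}(\log D)^{\otimes g}\otimes\cL_d\big)
\]
which sends $1$ to $\one$ and under which cup product with the Atiyah--Bott classes is given by
\begin{equation}\label{cartan}
a_u=u,\qquad b^i_u=(du\wedge\,)_i,\qquad b_u^{i+g}=(\iota_{v_u})_i,\qquad f_u=-L_{v_u}\qquad(1\leq i\leq g).
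\end{equation}
Here the subscript $i$ indicates the tensor factor, and $L$ is the Lie derivative.
\end{thm}

No coprimality is assumed. The variety $\Jb$ does not depend on $g$ or $d$, and the genus enters only as a tensor power. This yields Theorem \ref{kn} for all groups. Let $\mu$ be a partition with at most $g$ rows and at most $\ell$ columns, with transpose $\mu'$, and let $V_\mu$ be the corresponding irreducible representation of $Sp(2g)$. Put $\mu^*=(g-\mu'_\ell,\ldots,g-\mu'_1)$. Let $\Omega_{\mu^*}$ be the bundle associated to $\Omega$ by the representation of $Sp(2\ell)$ of highest weight $\mu^*$.

\begin{cor}\label{howe}
There is an $Sp(2g)$-equivariant isomorphism, linear over the classes $a_u$ and $f_u$,
\[
H^*(\cM^{ss})\cong\bigoplus_\mu V_\mu\otimes H^\ell(\Jb,\Omega_{\mu^*}\otimes\cL_d).
\]
In particular, the multiplicity module of $V_\mu$ in genus $g$ is that of $V_{(\ell,\mu)}$ in genus $g+1$.
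\end{cor}

\begin{remark}
Rozansky and Witten \cite{RW} attach to a compact holomorphic symplectic manifold $X$ a field theory whose state space on $\Sigma$ is $H^*(X,(\Omega_X^\bullet)^{\otimes g})$. They argued that taking $X$ to be the Atiyah--Hitchin manifold gives the gauge theory of flat $SU(2)$-connections, and Teleman \cite{T2} proposed $J$ as the target for a general group. Since $J$ is affine, the formula as it stands gives an infinite-dimensional space. Theorem \ref{main} identifies the condition at infinity which corresponds to semistability.

The closest mathematical precedents concern the affine Grassmannian. Ginzburg \cite{Gin} and Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM} described its equivariant cohomology and homology in terms of $J$, and B\u{a}libanu \cite{Bal} recovered $\Jb$ from that homology by a Rees construction. We use the theorem of \cite{BFM} in the proof.
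\end{remark}

We apply Theorem \ref{main} to a refinement of Theorem \ref{ek} introduced by Lim, Moreira and Pi \cite{LMP}. Let $g\geq2$. Give each K\"unneth component of the $k$th Chern class \emph{Chern degree} $k$, and let $C_iH^*(N_{r,d})$ be the span of the monomials of Chern degree at most $i$. Put
\[
\mathsf{P}_{r,d}(q,t)=\sum_{i,j}\dim \mathrm{gr}^C_iH^{i+j}(N_{r,d})\,q^it^j .
\]
Those authors computed $\mathsf P_{2,1}$ and found that it satisfies
\begin{equation}\label{symmetry}
\mathsf P_{r,d}(q,t)=q^{(r+2)(r-1)(g-1)}\,t^{r(r-1)(g-1)}\,\mathsf P_{r,d}(q^{-1},t^{-1}).
\end{equation}
They conjectured a formula in rank three, which they checked for $g=2,3$ \cite[Conjecture 0.7]{LMP}. They also asked whether \eqref{symmetry} holds for $d=1$ in every rank \cite[Question 0.8]{LMP}. We settle both problems.

\begin{thm}\label{rankthree}
The rank three conjecture of \cite{LMP} is true. That is, for every $g\geq 2$,
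\begin{align*}
\mathsf P_{3,1}(q,t)={}&\frac{(1+q^2t)^{2g}(1+q^3t^2)^{2g}}{(1-q^2)(1-q^2t^2)(1-q^3t)(1-q^3t^3)}
-\frac{q^{4g-2}(1+t)^{2g}(1+qt^2)^{2g}}{(1-q^2)(1-t^2)(1-qt)(1-q^3t^3)}\\
&+\frac{q^{4g-2}t^{2g}(1+q)^{2g}(1+t)^{2g}}{(1-t^2)(1-qt)(1-q^2t^2)(1-q^3t)} .
\end{align*}
In particular \eqref{symmetry} holds for $r=3$.
\end{thm}

\begin{thm}\label{failure}
Let $r\geq4$ and let $d$ be prime to $r$. Then \eqref{symmetry} fails for all sufficiently large $g$.
\end{thm}

We illustrate Theorem \ref{main} for $K=SU(2)$ and $\xi=-1$. Here $\Jb=\Aone\times\PP^1$, with coordinates $(u,[Y_0:Y_1])$, the boundary is $Y_0^2=uY_1^2$, and $\cL_d=\cO(-1)$. Thus $R_h=H^1(\Jb,(\Sym^h\Omega)(-1))$. Let $\omega$ be the symplectic form and $\lambda$ its contraction with the Euler vector field. Then $du\wedge\lambda$ is a nonzero constant times $u\omega$. So the sections $du,\lambda$ give a map $\cO^2\to\Omega$ whose determinant is a nonzero multiple of $u$, and multiplication by $u$ on $\Lambda^\bullet\Omega=\cO\oplus\Omega\oplus\cO$ factors through a trivial bundle. The same is then true of $u^g$ on $\cF$. Since $\cO(-1)$ has no cohomology, $a_u^g=0$, which is Newstead's conjecture.

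In general the ring generated by the $a_u$ is the coordinate ring of the scheme-theoretic support of $H^\ell(\Jb,\cF\otimes\cL_d)$ in $\Spec A$. A parabolic moduli space of \cite{GW} with holonomy near a generator of the centre is a flag bundle over some $N_{r,d}$, so its cohomology is obtained by extending scalars to $\CC[\ft]$. We do not treat other parabolic weights.

To prove Theorem \ref{main}, we compare Harder--Narasimhan truncations of $\cM$ with twists of $\cF\otimes\cL_d$ by boundary divisors. Their Poincar\'e series agree, by a fixed point formula on $\Jb$. For a large truncation, restriction to abelian bundles then identifies the two sides. Hecke modifications carry this identification back to the semistable locus.

\section{Combinatorial Preliminaries}

\begin{notn}
Let $T\subset G$ be a maximal torus with Lie algebra $\ft$, cocharacter lattice $\Lambda$ and coroot lattice $Q$, so that $d$ is a coset in $\Lambda/Q$. Fix a $W$-invariant inner product. Let $\varpi_j\in\ft^*$ be the basis dual to the simple coroots $\alpha_j$, and put $\rho=\sum\varpi_j$. We write $\nu_j=\varpi_j(\nu)$, and $\nu\leq\nu'$ means that $\nu_j\leq\nu'_j$ for all $j$. The letter $\theta$ always denotes a nonnegative integer multiple of the sum of the positive coroots. The polytope
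\[
\Pi_\theta=\{\nu\in\Lambda\otimes\mathbb R\mid w\nu\leq\theta\text{ for all }w\in W\}
\]
is the convex hull of $W\theta$, and $\Pi_\theta=-\Pi_\theta$.
\end{notn}

\begin{lem}\label{obtuse}
Let $z\in\Lambda\otimes\mathbb R$, and suppose that $(z,\alpha_j)\leq0$ whenever $z_j>0$. Then $z\leq0$.
\end{lem}

\begin{proof}
Put $z^+=\sum_{z_j>0}z_j\alpha_j$. Distinct simple coroots have nonpositive inner product, so $0\geq(z,z^+)\geq(z^+,z^+)$.
\end{proof}

For $I\subset\{1,\ldots,\ell\}$ let $M_I\subset G$ be the standard Levi subgroup, and let $d^I_1,\ldots,d^I_{|I|}$ be the degrees of the basic invariants of its derived group. For $G$ itself we write $d_k$. Let $n_I$ be the number of positive roots of $G$ which are not roots of $M_I$, and write their sum as $\sum_{j\notin I}m^I_j\varpi_j$. We recall the following facts from \cite[\S10]{AB} and \cite{LR}.

An $M_I$-bundle has a slope $\nu\in\Lambda\otimes\mathbb Q$, orthogonal to the $\alpha_j$ with $j\in I$. The topological types which induce $d$ are classified by the numbers $\nu_j\in\beta_j+\ZZ$, $j\notin I$. The stack of $M_I$-bundles of any one type has Poincar\'e series
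\[
P_I=\left(\frac{(1+s)^{2g}}{1-s^2}\right)^{\ell-|I|}\prod_{k=1}^{|I|}\frac{(1+s^{2d_k^I-1})^{2g}}{(1-s^{2d^I_k})(1-s^{2d^I_k-2})}.
\]
Write $P^{ss}_{I,\nu}$ for the series of its semistable part. The Harder--Narasimhan strata of $\cM$ are indexed by the types $(I,\nu)$ with $(\nu,\alpha_j)>0$ for $j\notin I$. Such a stratum has Poincar\'e series $P^{ss}_{I,\nu}$ and complex codimension
\[
c(I,\nu)=(g-1)n_I+\sum_{j\notin I}m^I_j\nu_j .
\]
The stratification is perfect, for $G$ and for each $M_I$. The strata with $\nu\leq\theta$ form an open substack $\cM_\theta$, the map $\DD\to H^*(\cM_\theta)$ is surjective, and $\cM_0=\cM^{ss}$.

For $\theta=0$ the next formula is due to Zagier \cite{Z2} and to Laumon and Rapoport \cite{LR}. As in \cite{LR}, the proof is a form of the Langlands lemma.

\begin{prop}\label{poincare}
The Poincar\'e series of $\cM_\theta$ is
\begin{equation}\label{series}
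\sum_I(-1)^{\ell-|I|}P_I\,s^{2(g-1)n_I}\prod_{j\notin I}\frac{s^{2m^I_j(\beta_j+\theta_j)}}{1-s^{2m^I_j}} .
\end{equation}
\end{prop}

\begin{proof}
Expanding the geometric series, \eqref{series} is the sum of $(-1)^{\ell-|I|}P_Is^{2c(I,\nu)}$ over the types $(I,\nu)$ with $\nu_j>\theta_j$ for all $j\notin I$. Now expand $P_I$ using the stratification for $M_I$. Codimensions add, so the total coefficient of $P^{ss}_{I',\nu}s^{2c(I',\nu)}$ is
\[
\prod_{j\notin I'}\Big([(\nu,\alpha_j)>0]-[\nu_j>\theta_j]\Big),
\]
where a bracket is $1$ if its condition holds and $0$ otherwise. Suppose that this product is nonzero. Then $\nu_j>\theta_j$ implies $(\nu,\alpha_j)\leq0$, whether or not $j\in I'$. As $\theta$ is dominant, Lemma \ref{obtuse} gives $\nu\leq\theta$. So the product is $1$ if $(I',\nu)$ indexes a stratum of $\cM_\theta$, and is $0$ otherwise.
\end{proof}

Fix a point $p\in\Sigma$. Let $\Gr_\theta$ be the closed Schubert variety of type $\theta$ in the affine Grassmannian of $G$. Its $T$-fixed points are indexed by $Q\cap\Pi_\theta$.

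\begin{lem}\label{modify}
If $E$ is semistable and $E'$ is a modification of $E$ at $p$ by a point of $\Gr_\theta$, then $E'\in\cM_\theta$.
\end{lem}

\begin{proof}
Let $(I,\nu)$ be the Harder--Narasimhan type of $E'$, and let $j\notin I$. Choose $n>0$ such that $G$ has a representation $V$ of highest weight $n\varpi_j$. The associated bundle $E'_V$ has a line subbundle of degree $n\nu_j$, and $E'_V\subset E_V(n\theta_jp)$. Since $E_V$ is semistable of degree zero, $\nu_j\leq\theta_j$. For $j\in I$ we have $(\nu-\theta,\alpha_j)\leq0$. Now apply Lemma \ref{obtuse}.
\end{proof}

\section{Algebraic Preliminaries}\label{algebra}

The group $\check G$ has a maximal torus $\check T$ with character lattice $Q$, and a Borel subgroup $\check B$ with simple roots $\alpha_j$. Let $(\mathsf e,2\rho,\mathsf f)$ be a principal triple in $\fg$. The inner product identifies the Kostant slice $\cS=\mathsf e+\fg^{\mathsf f}$ with $\Spec A$. We use the description of $\Jb$ as a family of Hessenberg varieties \cite[\S4]{Bal}.

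\begin{defn}
Let $\mathfrak h=\check{\mathfrak b}\oplus\bigoplus_j\fg_{-\alpha_j}$, and put
\[
\Jb=\{(X,k\check B)\in\cS\times\check G/\check B\mid \Ad_{k^{-1}}X\in\mathfrak h\}.
\]
Let $D_j$ be the locus where the component of $\Ad_{k^{-1}}X$ in $\fg_{-\alpha_j}$ vanishes. For $\lambda\in\Lambda$ let $\cO(\lambda)$ be the pullback of the homogeneous line bundle whose fibre at $\check B$ has weight $-\lambda$; thus $\cO(\alpha_j)=\cO(D_j)$. Put
\[
\cL_d=\cO(-\beta),\qquad \cG_\theta=\cF\otimes\cO(-\beta-\theta).
\]
The \emph{unit section} is $\sigma(X)=(X,w_0\check B)$.
\end{defn}

We need the following facts, for which see \cite{Kos,Bal}.

\begin{enumerate}
\item The action map $\check G\times\cS\to\fg$ is smooth. Hence $\Jb$ is cut out transversally, and $D=\sum D_j$ has simple normal crossings.
\item The action of $J$ on $\sigma$ identifies $J$ with $\Jb\setminus D$, which is dense in each fibre of $\Jb\to\cS$. So this projective morphism is flat, with integral Gorenstein fibres of dimension $\ell$. The symplectic form of $J$ extends to a nondegenerate logarithmic form, and $\sigma$ is Lagrangian. In particular $K_{\Jb}=\cO(-D)$.
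\item For $u\in A$, the differential of $u$ at $X$ is an element of $\fg$ centralising $X$. Its action on the flag variety defines the Hamiltonian vector field $v_u$, together with a lift to every $\cO(\lambda)$. The $v_{u_k}$ form a basis of the Lie algebra of $J$.
\item After base change to the regular part $\ft^{reg}$ of $\ft$, the family $\Jb$ becomes $\ft^{reg}\times\bar T$, where $\bar T\supset\check T$ is the toric variety of the Weyl chambers. Let $x_k$ be linear coordinates on $\ft$, and $y_k$ the dual logarithmic coordinates on $\check T$. The $dx_k,dy_k$ are a frame of $\Omega$, and $v_u=\sum_k(\partial_ku)\,\partial/\partial y_k$. The bundle $\cO(\lambda)$ has rational sections $e^\mu$, $\mu\in\lambda+Q$, which agree along $\sigma$. The orders of $e^\mu$ along the components of $D_j$ are the numbers $\lambda_j-(w\mu)_j$, $w\in W$.
\end{enumerate}

\begin{lem}\label{top}
Let $Z\to S$ be a flat projective morphism to a smooth affine variety, with integral Gorenstein fibres of dimension $\ell$ and a section $\sigma$ in its smooth locus. Let $\mathcal E$ be a vector bundle on $Z$.
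\begin{enumerate}
\item[(a)] The map from local cohomology $H^\ell_\sigma(Z,\mathcal E)\to H^\ell(Z,\mathcal E)$ is surjective.
\item[(b)] If $\dim S=\ell$ and the modules $H^i(Z,\mathcal E)$ with $i<\ell$ have finite length, then they vanish.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Both groups commute with base change, and the second is finitely generated. By Nakayama's lemma we may assume that $S$ is a point. The dual map then sends a section of $\mathcal E^*\otimes K_Z$ to its Taylor series at $\sigma$, and this is injective because $Z$ is integral.

(b) The cohomology is computed by a complex of finite projective modules in degrees $0,\ldots,\ell$. Apply the acyclicity lemma of \cite{PS}.
\end{proof}

The sheaves $\cG_\theta\subset\cG_0$ agree on $J$, so $\cH=H^\ell_\sigma(\Jb,\cG_\theta)$ is independent of $\theta$. The flows of the $v_{u_k}$ give formal coordinates $\delta_k$ along $\sigma$, with $v_{u_k}=\partial/\partial\delta_k$, and a formal generator of $\cL_d$ which they preserve. In these terms
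\[
\cH=A\otimes\frac{\CC[\delta_1^{-1},\ldots,\delta_\ell^{-1}]}{\delta_1\cdots\delta_\ell}\otimes\Lambda(du_k,d\delta_k)^{\otimes g}.
\]
The operators \eqref{cartan} for $u=u_1,\ldots,u_\ell$ commute in the graded sense. They make $\cH$ a free $\DD$-module with generator
\[
\one=\frac{(d\delta_1\wedge\cdots\wedge d\delta_\ell)^{\otimes g}}{\delta_1\cdots\delta_\ell}.
\]
We use the same symbol for the image of $\one$ in $H^\ell(\Jb,\cG_\theta)$. By Lemma \ref{top}(a), this image generates $H^\ell(\Jb,\cG_\theta)$ over $\DD$.

For $\nu\in d$, the stack of $T$-bundles of degree $\nu$ has cohomology ring $\CC[\ft]\otimes\Lambda(\zeta^i_k)$, where $x+\sum\zeta^i\gamma_i+\nu[\mathrm{pt}]$ is the $\ft$-valued Chern class of the universal bundle. Write $c|_\nu$ for the pullback of $c\in\DD$ to this stack. Taylor's formula gives
\begin{equation}\label{restrict}
a_u|_\nu=u,\qquad b^i_u|_\nu=\sum_k(\partial_ku)\zeta^i_k,\qquad f_u|_\nu=du(\nu)-\sum_{i=1}^g\sum_{k,l}(\partial_k\partial_lu)\,\zeta^i_k\zeta_l^{i+g}.
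\end{equation}
Let $\zeta_k^i$ and $\zeta_k^{i+g}$ act on $\CC(\ft)\otimes\Lambda(dx_k,dy_k)^{\otimes g}$ by $(dx_k\wedge\,)_i$ and $(\iota_{\partial/\partial y_k})_i$. This is a free module of rank one over $\CC(\ft)\otimes\Lambda(\zeta_k^i)$. For $\varphi\in\cH$ define an element of it by
\[
R_\nu(\varphi)=\Res_{y=0}\ e^\nu\varphi\ dy_1\cdots dy_\ell ,
\]
where the residue is applied to each coefficient of $\varphi$ in the frame given by (4).

\begin{lem}\label{residue}
The element $R_\nu(\one)$ is a generator of this module and is independent of $\nu$. For $c\in\DD$ we have $R_\nu(c\one)=c|_\nu\cdot R_\nu(\one)$. Moreover:
\begin{enumerate}
\item[(a)] If $c|_\nu=0$ for all $\nu\in d$, then $c=0$.
\item[(b)] The class $c\one\in H^\ell(\Jb,\cG_\theta)$ is $A$-torsion if and only if $c|_\nu=0$ for all $\nu\in d\cap\Pi_\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $\CC(\ft)$, the class $\one$ is a nonzero multiple of $(dy_1\wedge\cdots\wedge dy_\ell)^{\otimes g}/(y_1\cdots y_\ell)$. This proves the first assertion. We have $L_{v_u}dx_k=0$ and $L_{v_u}dy_l=\sum_k(\partial_k\partial_lu)\,dx_k$. Integration by parts therefore shows that $R_\nu$ carries the operators \eqref{cartan} to multiplication by the classes \eqref{restrict}.

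The characters $e^\nu$ span the jets of every order at $y=0$, so the $R_\nu$ have no common kernel. This proves (a). By (4), the forms $e^\nu dy_1\cdots dy_\ell$ with $(w\nu)_j<\beta_j+\theta_j$ for all $w,j$ are a basis of $H^0(\bar T,K_{\bar T}\otimes\cO(\beta+\theta))$. Since $(w\nu)_j\in\beta_j+\ZZ$ and $0<\beta_j\leq1$, this condition says that $\nu\in\Pi_\theta$. So (b) is Serre duality on the generic fibre.
\end{proof}

The same computation shows that the $\DD$-action on $\cH$ satisfies \eqref{cartan} for every $u\in A$.

\begin{prop}\label{vanishing}
If $\theta=0$ or $\theta$ is sufficiently large, then $H^i(\Jb,\cG_\theta)=0$ for $i\neq\ell$. For large $\theta$, the $A$-module $H^\ell(\Jb,\cG_\theta)$ is projective.
\end{prop}

\begin{proof}
The statements for large $\theta$ follow from Serre duality on the fibres and Serre vanishing, since the sum of the positive coroots defines an ample line bundle. For $\theta=0$ we use induction on $\ell$, the case $\ell=0$ being trivial. By Lemma \ref{top}(b), it is enough to prove vanishing away from the origin of $\Spec A$.

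Fix an index $j_0$, and let $\check M\subset\check G$ be the centraliser of the cocharacter $\varpi=\varpi_{j_0}$. Let $U$ be the open subset of the Kostant slice of $\check{\mathfrak m}$ whose elements act invertibly on $\fg/\check{\mathfrak m}$. These elements are regular in $\fg$, and $U\to\Spec A$ is \'etale. As $j_0$ varies, the images cover the complement of the origin. \'Etale locally on $U$, the pullback of $\Jb$ is conjugate to
\[
Z=\{(X,k\check B)\in U\times\check G/\check B\mid\Ad_{k^{-1}}X\in\mathfrak h\}.
\]
So we must show that $H^i(Z,\cG_0)=0$ for $i<\ell$.

The group $\CC^*$ acts on $Z$ over $U$ through $\varpi$. We allow fractional weights on line bundles. A fixed point has the form $(X,mw\check B)$ with $m\in\check M$, $w\in W$, and there $\cO(D_j)$ has weight $n_j=-\varpi(w\alpha_j)$. By transversality, the nonzero tangent weights are those of $\mathfrak h/\check{\mathfrak b}$, which are the nonzero $n_j$. If $n_j\neq0$, the point lies on $D_j$. Hence $\Omega$ has weight zero at the point, and $\cG_0$ has weight $-\sum\beta_jn_j$.

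We compute cohomology from the local cohomology groups along the Bia{\l}ynicki-Birula strata, as in \cite[\S2]{T1}. Let $Z_0$ be a fixed component, with attracting and repelling normal bundles $N_+$ and $N_-$. It contributes to $H^i(Z,\cG_0)$ a subquotient of
\[
H^{i-\operatorname{rk}N_-}\big(Z_0,\ \cG_0\otimes\Sym N_+^*\otimes\Sym N_-\otimes\det N_-\big).
\]
The weights which occur here are
\begin{equation}\label{weights}
-\sum_{n_j>0}(\beta_j+k_j)\,n_j-\sum_{n_j<0}(1-\beta_j+k_j)\,|n_j|,\qquad k_j\in\ZZ_{\geq0}.
\end{equation}
They are nonpositive. The same holds for the inverse action, so $H^i(Z,\cG_0)$ has weight zero.

If \eqref{weights} vanishes, no $n_j$ is positive. Then $w^{-1}\varpi$ is dominant, hence equal to $\varpi$. So $Z_0=Z\cap(U\times\check M\check B/\check B)$, and $N_-=\cO(D_{j_0})$. We must also have $\beta_{j_0}=1$ and $k_{j_0}=0$. Thus $H^i(Z,\cG_0)$ is zero if $\beta_{j_0}<1$, and otherwise equals
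\[
H^{i-1}\Big(Z_0,\ \cF\otimes\cO\big(-\textstyle\sum_{j\neq j_0}\beta_j\alpha_j\big)\Big).
\]
Let $\Jb'\to\cS'$ be our family for the adjoint group of $\check M$. Then $U$ is open in $\Aone\times\cS'$, and $Z_0$ is the pullback of $\Jb'$. It is a component of $D_{j_0}$, and the other $D_j$ cut out its boundary. By the residue sequence, $\Omega|_{Z_0}$ is an iterated extension of the pullback of $\Omega'$ and two trivial line bundles. So $\cF|_{Z_0}$ is an iterated extension of copies of the pullback of $\cF'$. By induction, the last group vanishes for $i-1<\ell-1$.
\end{proof}

We now introduce a grading. Let $z\in\CC^*$ act on $\Jb$ by
\[
z\cdot(X,k\check B)=\big(z\Ad_{\rho(z)^{-1}}X,\ \rho(z)^{-1}k\check B\big).
\]
This contracts $\cS$ to $\mathsf e$, with tangent weights $d_k$. We say that a coordinate has \emph{weight} $n$ if it is dual to a tangent vector of weight $n$. Linearise $\cO(\lambda)$ as the rational divisor $\sum\lambda_jD_j$. Give a section of $\cG_\theta$ of weight $n$ and total form degree $n'$ the degree $2n-n'$, shifted by a constant so that $\one$ has degree zero. The operators \eqref{cartan} then have the degrees of the corresponding cohomology classes.

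The fixed points lie in the fibre over $\mathsf e$, which is the Peterson variety. As is well known, they are the points $w_I\check B$, where $w_I$ is the longest element of the Weyl group of $M_I$. The point $w_I\check B$ lies on $D_j$ exactly when $j\notin I$.

\begin{lem}\label{tangent}
The tangent weights at $w_I\check B$ are $m_j^I$ for $j\notin I$, in the directions normal to the $D_j$; the number $1$, taken $\ell-|I|$ times; and the numbers $d^I_k$ and $1-d_k^I$.
\end{lem}

\begin{proof}
The equation of $\Jb$ is equivariant when its target is twisted by weight $1$. So the character of the tangent space is
\[
\sum_kz^{d_k}+(1-z)\sum_{\alpha>0}z^{\rho(w_I\alpha)}+\sum_jz^{1+\rho(w_I\alpha_j)},
\]
where $\alpha$ runs over the positive roots of $\check G$, and the last sum records the weights of the $\cO(D_j)$. The number $1+\rho(w_I\alpha_j)$ is $0$ for $j\in I$ and $m^I_j$ for $j\notin I$. The element $w_I$ sends the positive roots spanned by $I$ to the negative ones, and permutes the other positive roots. Kostant's identity $(1-z)\sum_{\alpha>0}z^{\rho(\alpha)}=\sum_k(z-z^{d_k})$, applied to both root systems, turns the character into
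\[
(\ell-|I|)z+\sum_k\big(z^{d^I_k}+z^{1-d^I_k}\big)+\sum_{j\notin I}z^{m^I_j}.\qedhere
\]
\end{proof}

\begin{prop}\label{hilbert}
If $\theta=0$ or $\theta$ is sufficiently large, then $H^\ell(\Jb,\cG_\theta)$ and $H^*(\cM_\theta)$ have the same dimension in each degree.
\end{prop}

\begin{proof}
Since $\Jb$ is projective over $\cS$ and the action contracts $\cS$, the Lefschetz formula \cite{Tho} computes the graded Euler characteristic of $\cG_\theta$. By Lemma \ref{tangent}, a frame of $\Omega$ at $w_I\check B$ has degrees $\pm1$, each $\ell-|I|$ times, and $\pm(2d_k^I-1)$. Before the shift in degree, this point contributes
\[
\left(\frac{(1+s)^g(1+s^{-1})^g}{1-s^2}\right)^{\ell-|I|}\prod_k\frac{(1+s^{2d^I_k-1})^g(1+s^{1-2d^I_k})^g}{(1-s^{2d^I_k})(1-s^{2-2d^I_k})}\ \prod_{j\notin I}\frac{s^{2m^I_j(\beta_j+\theta_j)}}{1-s^{2m^I_j}}.
\]
The factor in front of the last product equals $(-1)^{|I|}P_I\,s^{(1-g)\dim M_I-\ell}$. The unshifted degree of $\one$ is $(1-g)\dim G-\ell$, and $\dim G-\dim M_I=2n_I$. So the Euler characteristic is $(-1)^\ell$ times \eqref{series}. Now apply Propositions \ref{poincare} and \ref{vanishing}.
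\end{proof}

\section{Proof of the main theorem}

\begin{defn}
Let $\Itop_\theta$ be the kernel of $\DD\to H^*(\cM_\theta)$. Let $\Ialg_\theta$ be the kernel of the map $\DD\to H^\ell(\Jb,\cG_\theta)$ given by $c\mapsto c\one$.
\end{defn}

Both maps are surjective. By Proposition \ref{hilbert}, when $\theta$ is zero or large, either inclusion between the two ideals implies that they are equal.

\begin{lem}\label{large}
For sufficiently large $\theta$ we have $\Itop_\theta=\Ialg_\theta$.
\end{lem}

\begin{proof}
A $T$-bundle of degree $\nu$ induces a $G$-bundle whose Harder--Narasimhan slope is the dominant element of $W\nu$. So if $c\in\Itop_\theta$, then $c|_\nu=0$ for all $\nu\in d\cap\Pi_\theta$. By Lemma \ref{residue}(b) the class $c\one$ is torsion, and by Proposition \ref{vanishing} it is zero.
\end{proof}

A section $h\in H^0(\Jb,\cO(\theta))$ restricts to a function on $J$. By fact (4) it has the form
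\[
h=\sum_{\kappa\in Q\cap\Pi_\theta}h_\kappa e^\kappa,\qquad h_\kappa\in\CC(\ft).
\]
Multiplication by $h$ on $\cH=\DD\one$ defines an operator $T_h$ on $\DD$. By Lemma \ref{residue},
\begin{equation}\label{heckeformula}
(T_hc)|_\nu=\sum_\kappa h_\kappa\ c|_{\nu+\kappa}.
\end{equation}

\begin{lem}\label{generate}
The ideal $\Ialg_0$ is contained in the sum of the spaces $T_h\Ialg_\theta$, for $h\in H^0(\Jb,\cO(\theta))$.
\end{lem}

\begin{proof}
Choose sections $h_1,\ldots,h_n$ which generate $\cO(\theta)$. They give an exact sequence of vector bundles $0\to\mathcal K\to\cG_\theta^{\oplus n}\to\cG_0\to0$. Let $c\in\Ialg_0$, and lift $c\one\in\cH$ to $(c_1\one,\ldots,c_n\one)\in\cH^{\oplus n}$. The image of this lift in $H^\ell(\Jb,\cG_\theta)^{\oplus n}$ comes from $H^\ell(\Jb,\mathcal K)$. By Lemma \ref{top}(a) it comes from an element of $H^\ell_\sigma(\Jb,\mathcal K)$. After subtracting that element we have $c_i\in\Ialg_\theta$ and $c=\sum T_{h_i}c_i$.
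\end{proof}

\begin{lem}\label{hecke}
For $h\in H^0(\Jb,\cO(\theta))$ we have $T_h\Itop_\theta\subset\Itop_0$.
\end{lem}

\begin{proof}
Let $\Gr$ be the neutral component of the affine Grassmannian. By \cite[Theorem 2.12]{BFM}, the ring $\CC[J]$ is isomorphic to the equivariant homology $H^G_*(\Gr)$, and over $\CC(\ft)$ the isomorphism sends $e^\kappa$ to the class of the fixed point $\kappa$. We label the fixed points so that modification by $\kappa$ adds $\kappa$ to the degree of a $T$-bundle; the opposite labelling differs by inversion on $J$. The Schubert cells show that $H^G_*(\Gr)/H^G_*(\Gr_\theta)$ is torsion-free over $A$. Since $h$ involves only fixed points of $\Gr_\theta$, it follows that
\[
h\in H_*^G(\Gr_\theta)=\operatorname{Hom}_A(H^*_G(\Gr_\theta),A).
\]

Let $\mathcal Y$ be the stack of pairs $(E,E')$ with $E\in\cM$ and $E'$ a modification of $E$ at $p$ by a point of $\Gr_\theta$. Let $\pi,\pi':\mathcal Y\to\cM$ be the two projections. The map $\pi$ is a fibre bundle with fibre $\Gr_\theta$, and the Leray--Hirsch theorem gives $H^*(\mathcal Y)=\DD\otimes_AH^*_G(\Gr_\theta)$, compatibly with base change. Put
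\[
T'_hc=(1\otimes h)(\pi'^*c)\in\DD .
\]
Over the stack of $T$-bundles of degree $\nu$, each fixed point $\kappa$ gives a section of $\pi$, along which $\pi'^*c$ restricts to $c|_{\nu+\kappa}$. So $T'_h$ also satisfies \eqref{heckeformula}, and $T'_h=T_h$ by Lemma \ref{residue}(a).

If $c$ vanishes on $\cM_\theta$, then $\pi'^*c$ vanishes on $\pi^{-1}(\cM^{ss})$ by Lemma \ref{modify}. Hence $T'_hc$ vanishes on $\cM^{ss}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The vanishing statement is Proposition \ref{vanishing}. Take $\theta$ large. By Lemmas \ref{generate}, \ref{large} and \ref{hecke},
\[
\Ialg_0\subset\sum_hT_h\Ialg_\theta=\sum_hT_h\Itop_\theta\subset\Itop_0 .
\]
By Proposition \ref{hilbert} the outer ideals are equal. So $c\mapsto c\one$ induces the required isomorphism. It is unique because the Atiyah--Bott classes generate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{howe}]
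Use the symplectic form to identify $\Omega$ with its dual. Exterior products and contractions make $\cF$ the spinor bundle of $\Omega\otimes\CC^{2g}$, whose quadratic form is the product of the two symplectic forms. So $Sp(2g)$ acts $\cO$-linearly on $\cF$, and skew Howe duality \cite[\S3.8]{How} gives $\cF=\bigoplus_\mu V_\mu\otimes\Omega_{\mu^*}$.

This action commutes with $u$, and with $L_{v_u}$ because $v_u$ is symplectic. It transforms the operators $b^i_u$ by the standard representation. The conormal bundle $N^*\subset\Omega|_\sigma$ is Lagrangian, and the numerator of $\one$ spans the line annihilated by $N^*\otimes\CC^{2g}$. This line is stable under $Sp(2g)$, so $\one$ is invariant. Hence the isomorphism of Theorem \ref{main} is equivariant.
\end{proof}

\section{The Chern filtration in rank three}

From now on $G=PGL_r$, $\ell=r-1$, and $d$ is prime to $r$. We replace $\cS$ by the conjugate family of companion matrices. Thus $\cS$ is the space of polynomials $P=x^r+u_2x^{r-2}+\cdots+u_r$. We index the generators of $A$ in this way, and write $a_k,b_k^i,f_k$ for the corresponding generators of $\DD$. Up to signs, the generators of \cite{LMP} differ from these by adding a multiple of $a_{k-1}$ to $f_k$, which does not change the Chern filtration.

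Let $B=A[x]/(P)$, with norm $\Nm$. Then $\Jb$ is the variety of flags $F_\bullet$ in $B$ with $xF_k\subset F_{k+1}$, and $D_k$ is given by $xF_k\subset F_k$. A point $Y\in J=B^\times/\CC^*$ corresponds to the flag $F_k=Y\langle1,\ldots,x^{k-1}\rangle$.

In this section $r=3$ and $d=1$, so $\cL_d=F_1$. The map $\Jb\to\PP(B)$ given by $F_1$ is the blow-up of the scheme of eigenlines of $x$. The Chern filtration measures order of vanishing along $\sigma$, so we degenerate $J$ to its Lie algebra. A related degeneration of the toric fibre $\bar T$ is studied in \cite{IKLPR}.

\begin{defn}
On $\cS\times\Aone\times\PP^2$, with coordinates $(P,\epsilon,[Y_0:Y_1:Y_2])$, put
\[
Y=Y_0+\epsilon\big(Y_1x+Y_2(x^2+\tfrac23u_2)\big).
\]
In the chart $Y_2=1$ put $z=Y_1$ and $w=Y_0-\epsilon(z^2+\frac13u_2)$, so that
\begin{equation}\label{Yformula}
(x-z)Y=w(x-z)-\epsilon P(z)\quad\text{in }B.
\end{equation}
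Let $\cX$ be the blow-up along $w=P(z)=0$, let $\cL$ be the pullback of $\cO(-1)$, and let $\cD$ be the reduced divisor of $\Nm(Y)$.
\end{defn}

The centre of the blow-up is smooth over $\Aone$, and finite and flat over $\cS\times\Aone$. So $\cX$ is smooth over $\Aone$, and flat over $\cS\times\Aone$ with integral Gorenstein fibres. Over $\epsilon\neq0$, the element $Y$ identifies $(\cX,\cD)$ with $\CC^*\times(\Jb,D)$. Let $\Omega_\cX$ be the reflexive sheaf which equals $\Omega^1_{\cX/\Aone}(\log\cD)$ outside the codimension two set $\cD\cap\{\epsilon=0\}$.

A two-dimensional torus acts on $\cX$. We record its weights as monomials:
\[
u_k:\ q^kt^k,\qquad\epsilon:\ qt^{-1},\qquad Y_1/Y_0:\ q^{-2},\qquad Y_2/Y_0:\ q^{-3}t^{-1}.
\]
We give the exterior derivative weight $t^{-1}$, and the section $1/Y_0$ of $\cL$ weight $1$. There are four fixed points, all over $P=x^3$, $\epsilon=0$. They are $p_0=[1:0:0]$, $p_1=[0:1:0]$, the origin $p_2$ of the chart $w=\kappa'P(z)$, and the origin $p_3$ of the chart $P(z)=\kappa w$.

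\begin{lem}\label{table}
The sheaf $\Omega_\cX$ is locally free. On the fibre $\cX_0$ over $\epsilon=0$, the weights at the fixed points are as follows.
\[
\begin{array}{c|c|c|c}
&\text{local coordinates}&\text{frame of }\Omega_\cX&\text{generator of }\cL\\ \hline
p_0&q^2t^2,\ q^3t^3,\ q^{-2},\ q^{-3}t^{-1}&(q^2t)^{\pm1},\ (q^3t^2)^{\pm1}&1\\
p_1&q^2t^2,\ q^3t^3,\ q^2,\ q^{-1}t^{-1}&t^{\pm1},\ (qt^2)^{\pm1}&q^2\\
p_2&q^2t^2,\ q^3t^3,\ qt,\ t^{-2}&t^{\pm1},\ (qt^2)^{\pm1}&q^3t\\
p_3&q^2t^2,\ qt,\ q^3t,\ t^2&t^{\pm1},\ q^{\pm1}&q^3t
\end{array}
\]
\end{lem}

\begin{proof}
The coordinates, in order, are $(u_2,u_3,Y_1/Y_0,Y_2/Y_0)$, $(u_2,u_3,Y_0/Y_1,Y_2/Y_1)$, $(u_2,u_3,z,\kappa')$ and $(u_2,z,w,\kappa)$. The generators of $\cL$ are $1/Y_0$, $1/Y_1$, $1/Y_2$ and $1/Y_2$.

The subgroup $t=1$ contracts $\cS\times\Aone$, so every nonempty closed invariant subset of $\cX$ contains a fixed point. It is therefore enough to find frames at the $p_i$. We use Saito's criterion \cite{Sai}: logarithmic forms are a frame if their product generates $K_{\cX/\Aone}(\cD)$, and dually for vector fields. The point $p_0$ is not on $\cD$, so there is nothing to prove there.

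Near $p_3$, equation \eqref{Yformula} gives $\Nm(Y)=w^2w'$, where
\[
w'=P(z+\epsilon\kappa)/\kappa=w+\epsilon v,\qquad v=u_2+3z^2+3\epsilon z\kappa+\epsilon^2\kappa^2 .
\]
The forms
\[
dz,\qquad d\kappa,\qquad\frac{dw}w,\qquad\frac1\epsilon\, d\log\frac{w'}w=\frac{w\,dv-v\,dw}{ww'}
\]
are sections of $\Omega_\cX$ with product $dz\,d\kappa\,dw\,du_2/(ww')$. So they are a frame. Their weights are $q,t,t^{-1},q^{-1}$.

For $p_1$ and $p_2$, consider pairs of polynomials $l=Y_2x-Y_1\neq0$ and $l'=c_2x-c_1$, modulo $(l,l')\sim(\lambda l,\lambda^{-1}l')$. Put
\[
\epsilon=c_1Y_2-c_2Y_1,\qquad Y_0=c_1\big(Y_1^2+\tfrac13u_2Y_2^2\big)+c_2\big(\tfrac23u_2Y_1Y_2+u_3Y_2^2\big).
\]
This identifies the space of triples $(P,l,l')$ with $\cX$ near both points. Indeed, for $Y_2=1$ it gives the chart at $p_2$, with $\kappa'=c_2$. For $Y_1=1$, the linear map $(c_1,c_2)\mapsto(Y_0,\epsilon)$ is invertible near $Y_2=0$. By \eqref{Yformula} we have $\Nm(Y)=\pm\Nm(l)^2\Nm(l')$. So $\cD$ has equation $\Nm(\chi)=0$, where $\chi=ll'$.

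Now allow $P$ to be any monic cubic. This multiplies the chart by a line, along which $\partial_x$ translates. There are five vector fields which preserve $\epsilon$ and $\cD$. Three are $\partial_x$, $x\partial_x$ and $x^2\partial_x$, acting through $SL_2$ on $l$, $l'$ and the roots of $P$. The other two fix $l,l'$ and are given by $\dot P=\chi$ and $\dot P=x\chi$ in $B$.

We compute their determinant for $Y_2=1$, where $\chi=\kappa'(x-z)^2-\epsilon(x-z)$. The relative volume form $dz\,d\kappa'$ is $\pm dY_2\,dc_1$ in the chart $Y_1=1$, so the result holds near both points. The field $\partial_x$ has $\dot z=1$ and $\dot\kappa'=0$. The field $(x-z)\partial_x$ has $\dot z=0$ and $\dot\kappa'=\pm\kappa'$. The field $\chi\partial_x$ fixes $z$ and $\kappa'$, and has $\dot P=\pm\chi P'$. Replacing $x^2\partial_x$ by $\chi\partial_x$ multiplies the determinant by $\kappa'$. So the determinant is
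\[
\pm\det(\chi,x\chi,P'\chi)=\pm3\Nm(\chi),
\]
and the five fields are a frame. Since $x$ has weight $qt$ and $\chi$ has weight $q^2$, the four fields other than $\partial_x$ have weights $1,qt,q^{-1}t^{-3},t^{-2}$. The dual forms have weights $t^{-1},q^{-1}t^{-2},qt^2,t$.
\end{proof}

Put $\cG=(\Lambda^\bullet\Omega_\cX)^{\otimes g}\otimes\cL$.

\begin{lem}\label{special}
We have $H^i(\cX_0,\cG)=0$ for $i\neq2$.
\end{lem}

\begin{proof}
By Lemma \ref{top}(b), it is enough to show that $\cG$ has no cohomology on the fibre of $\cX_0$ over each $P\neq x^3$. Such a $P$ has a simple root. So \'etale locally on $\cS$ we have $B=\cO[x']/(x'^2-e)\times\cO$ for a function $e$. In suitable linear coordinates $[Y_0':Y_1':Y_2']$ on $\PP^2$, valid for all $\epsilon$,
\[
Y=(Y_0'+\epsilon Y_1'x',\ Y_0'+\epsilon Y_2').
\]
The point $[0:0:1]$ is one component of the centre of the blow-up, and the rest lies in $Y_0'^2=\epsilon^2eY_1'^2$. Put $a=Y_1'/Y_0'$ and $b=Y_2'/Y_0'$. Then $\cX$ contains the open set
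\[
\{(a,b)\in\Aone\times\PP^1\mid\epsilon^2ea^2\neq1\}.
\]
On it, $\cD$ is the union of $b=\infty$ and $1+\epsilon b=0$, and $\Omega_\cX$ has the frame $du_2,du_3,da,db/(1+\epsilon b)$.

So both $\cG$ and its Serre dual restrict to sums of copies of $\cO(-1)$ on the lines $a=\mathrm{const}$. These lines cover a dense subset of the fibre, so $H^0$ and $H^2$ of the fibre vanish. The Euler characteristic is constant over $\cS\times\Aone$. It is zero by Theorem \ref{main} at $\epsilon=1$, since $H^*(N_{3,1})$ is a torsion $A$-module. So $H^1$ vanishes too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankthree}]
Let $\mathbb M=H^2(\cX,\cG)$. By Lemma \ref{special} it has no $\epsilon$-torsion, and $\mathbb M/\epsilon\mathbb M=H^2(\cX_0,\cG)$. By Theorem \ref{main}, $\mathbb M/(\epsilon-1)\mathbb M=H^*(N_{3,1})$.

Along the section $Y_1=Y_2=0$, the functions $\delta'_k=\delta_k/\epsilon$ are the components of the trace-free part of $\epsilon^{-1}\log(Y/Y_0)$. So they are formal coordinates for all $\epsilon$, and $\partial/\partial\delta'_k=\epsilon v_{u_k}$. The invariant section $\Nm(Y)^{-1/3}$ is a formal generator of $\cL$. Thus the local cohomology of $\cG$ along this section is free of rank one over $\DD[\epsilon]$, acting by \eqref{cartan} with $\epsilon v_u$ in place of $v_u$. Its generator
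\[
\one'=(d\delta'_2\wedge d\delta'_3)^{\otimes g}/(\delta'_2\delta'_3)
\]
has weight $q^{5-5g}t^{1-3g}$, and the operators $a_k,b_k^i,f_k$ have weights $q^kt^k,q^kt^{k-1},q^kt^{k-2}$. These are exactly their weights in the definition of $\mathsf P_{3,1}$.

By Lemma \ref{top}(a), $\mathbb M$ is a bigraded quotient of $\DD[\epsilon]\one'$, where $\epsilon$ has Chern degree $1$ and cohomological degree $0$. As there is no $\epsilon$-torsion, setting $\epsilon=1$ maps the part of $\mathbb M$ of Chern degree $i$ isomorphically onto $C_iH^*(N_{3,1})$. Therefore
\[
\mathrm{gr}^CH^*(N_{3,1})\cong H^2(\cX_0,\cG).
\]

Apply the Lefschetz formula on $\cX_0$, using Lemma \ref{table}, and divide by the weight of $\one'$. The point $p_0$ gives the first term of the theorem, and $p_3$ gives the third. For $p_1$ and $p_2$ we have
\[
\frac{q^2}{(1-q^2)(1-q^{-1}t^{-1})}+\frac{q^3t}{(1-qt)(1-t^{-2})}=-\frac{q^3t\,(1+qt)}{(1-q^2)(1-t^2)} .
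\]
Multiplying this by the common factor
\[
q^{5g-5}t^{3g-1}\cdot\frac{(qt^3)^{-g}(1+t)^{2g}(1+qt^2)^{2g}}{(1-q^2t^2)(1-q^3t^3)}
\]
gives the second term.
\end{proof}

\section{The Chern filtration in higher rank}

Fix $r\geq4$ and $d$. Put $H=H^*(N_{r,d})$ and $m=\ell(g-1)$. Give $a_k,b^i_k,f_k$ the \emph{orders} $0,1,2$, so that the order of a monomial is twice its Chern degree minus its cohomological degree. Let $H_{\leq n}$ be the span of the monomials of order at most $n$. Thus $H_{\leq0}$ is the ring of Theorem \ref{ek}. By \cite[Theorem 0.2]{LMP}, which is based on \cite{EK1}, the integral over $N_{r,d}$ vanishes on $H_{\leq2m-1}$.

Let $A_+\subset A$ be the ideal of the origin. We will compare the socle of $H_{\leq0}$ with the space
\[
E_g=\big(H/(H_{\leq2m-1}+A_+H)\big)^* .
\]

\begin{lem}\label{socle}
The dimension of the socle of $H_{\leq0}$ is bounded independently of $g$.
\end{lem}

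\begin{proof}
Let $\tau_2,\ldots,\tau_r$ be formal variables, let $u\in A$, and let $c$ be a monomial in the $b^i_k$. The Jeffrey--Kirwan formula \cite[Theorem 9.12]{JK}, in the form recalled in \cite[\S2]{EK1}, has the shape
\[
\int_{N_{r,d}}a_u\,c\,\exp\Big(f_2+\sum\tau_kf_k\Big)=\Res\frac{u\,\Theta_c\,U}{\prod_{i<j}(x_i-x_j)^{2g-2}\prod_j(x_j-x_{j+1})}.
\]
Here $\Res$ is an iterated residue at $0\in\ft$. The factor $\Theta_c\in A[\tau]$ is a constant times an integral over $2g$ copies of the compact maximal torus. For $c=1$ it is a nonzero multiple of the $g$th power of the Hessian determinant of $u_2+\sum\tau_ku_k$, so it is a unit of $A[[\tau]]$. The factor $U\in\CC[[\ft]][[\tau]]$ is a sum of exponentials multiplied by Todd-type series, and it does not depend on $g$, $u$ or $c$.

The coefficients of $U$ generate a submodule of $\CC[[\ft]]$ over the completion of $A$. It has finitely many generators $U_1,\ldots,U_n$, independent of $g$. Let $\lambda_i(u)$ be the residue above with $\Theta_cU$ replaced by $U_i$. This is a linear form on $A$ which vanishes in high degrees. By Poincar\'e duality and the invertibility of $\Theta_1$, we have $a_u=0$ if and only if $\lambda_i(uA)=0$ for all $i$. So $H_{\leq0}$ embeds in a direct sum of $n$ local Artinian Gorenstein quotients of $A$, and its socle has dimension at most $n$.
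\end{proof}

\begin{lem}\label{many}
The dimension of $E_g$ tends to infinity with $g$.
\end{lem}

\begin{proof}
Let $\cP$ be the fibre of $\Jb$ over $P=x^r$. By Theorem \ref{main}, base change and Serre duality,
\[
(H/A_+H)^*=H^0(\cP,\cF^*\otimes\cL'),\qquad\cL'=\cL_d^{-1}(-D).
\]
The pairing of a section with $c\in\DD$ is its residue against $c\one$ at the identity. The open set $J_0=\cP\setminus D$ is the group of elements $Y=1+y_1x+\cdots+y_\ell x^\ell$. Let $\eta$ be an invariant generator of $\cL'$ on $J_0$, and put
\[
\mathbf v=v_{u_2}\wedge\cdots\wedge v_{u_r},\qquad S=\frac{y_1y_3-y_2^2}{y_1^2}.
\]
Up to a constant, $S$ is the Schwarzian derivative of $Y$ at $x=0$; it is defined because $r\geq4$. We claim that for each $n\geq0$ the section
\begin{equation}\label{sections}
y_1^m\,S^n\ \mathbf v^{\otimes g}\otimes\eta
\end{equation}
is regular on $\cP$ once $g$ is large.

The claim implies the lemma. The sections \eqref{sections} are linearly independent, and they annihilate every monomial containing some $a_k$ or $b_k^i$. Since $y_1^mS^n$ vanishes to order $m$ at the identity, they also annihilate every product of fewer than $m$ classes $f_k$. So they lie in $E_g$.

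To prove the claim we construct vector fields $\xi_1,\ldots,\xi_\ell$ on $\Jb$. Let $\phi_k$ be the trace-free part of $x^k\in B$, and define $\xi_k$ on $J$ by
\[
\dot P=-\phi_kP',\qquad\dot Y=-\phi_kY'\qquad\text{in }B,
\]
where $Y$ is represented by a polynomial of degree less than $r$. Where $P$ has distinct roots $x_i$, this field moves the roots and fixes the values $Y(x_i)$. It is therefore horizontal on $\ft^{reg}\times\bar T$. So $\xi_k$ is a logarithmic vector field outside a set of codimension two, and hence on all of $\Jb$. Let $\Psi$ be the restriction of $\xi_1\wedge\cdots\wedge\xi_\ell$ to $\cP$. On $J_0$ we have $\dot P=0$ and $\dot Y/Y=-x^kY'/Y$. Thus $\Psi$ is a nonzero multiple of $y_1^\ell\mathbf v$, and \eqref{sections} is a nonzero multiple of
\[
\Psi^{\otimes g}\otimes S^ny_1^{-\ell}\eta .
\]
The second factor does not depend on $g$. It suffices to show that it is regular where $\Psi\neq0$, because its poles are then cleared by a high power of the ideal of $\Psi$. As $\cP$ is Cohen--Macaulay, regularity can be checked in codimension one. It is clear on $J_0\cap\{y_1\neq0\}$. Each set $D_k\cap\cP$ is given by $F_k=x^{r-k}B$, so it is the product of the Peterson varieties of $PGL_k$ and $PGL_{r-k}$ and is irreducible. We consider its generic point.

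Suppose $2\leq k\leq r-2$. We show that $\Psi$ vanishes there. Use the $\CC^*$-action of Section \ref{algebra}, with $I$ the complement of $k$. The set $D_k\cap\cP$ contains a dense affine space centred at $w_I\check B$, whose coordinates have the negative weights $1-d^I_j$. Here $d^I_j\leq r-2$. By Lemma \ref{tangent}, on this affine space $\Omega^*$ has a frame of derivations of weights at most $r-3$. But $\xi_\ell$ has weight $r-2$, so it vanishes there.

Suppose $k=r-1$. At the generic point, $Y=Y_0+Y_1x+\cdots$ has $Y_0=0$ and $Y_1\neq0$. The map $\Jb\to\PP(B)$ is an isomorphism near this point, and $D_{r-1}$ has equation $\Nm(Y)$, which is $Y_0^r$ on $\cP$. Up to a constant, $\eta^r$ is the canonical rational section of $\cO(-\sum r(1-\beta_j)D_j)$. So $\eta$ has a pole of order $r(1-\beta_{r-1})\leq\ell$ along $Y_0=0$. The function $y_1=Y_1/Y_0$ has a simple pole, and $S=(Y_1Y_3-Y_2^2)/Y_1^2$ is regular. Hence $S^ny_1^{-\ell}\eta$ is regular.

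Suppose $k=1$. The map $Y\mapsto Y^{-1}$ extends to $\Jb$, by taking orthogonal flags for the residue pairing on $B$. It exchanges $D_1$ and $D_{r-1}$, sends $y_1$ to $-y_1$, and fixes $S$. So the previous argument applies, with $\beta_1$ in place of $\beta_{r-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{failure}]
The coefficient of $q^it^j$ in $\mathsf P_{r,d}$ counts classes of order $i-j$, so \eqref{symmetry} exchanges the orders $n$ and $2m-n$. If it holds, then $\dim H/H_{\leq2m-1}=\dim H_{\leq0}$. Now $H_{\leq2m-1}$ is orthogonal to $H_{\leq0}$ under the Poincar\'e pairing. So it is the whole orthogonal complement, and $(H/H_{\leq2m-1})^*\cong H_{\leq0}$ as $A$-modules. It follows that $E_g$ is isomorphic to the socle of $H_{\leq0}$. For large $g$ this contradicts Lemmas \ref{socle} and \ref{many}.
\end{proof}

\end{document}
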